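\documentclass[11pt, reqno]{amsart}

\usepackage{amsmath,amsfonts,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{claim}[theorem]{Claim}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\theoremstyle{remark}
\newtheorem{case}{Case}

\numberwithin{equation}{section}

\newcommand{\dd}{\; \mathrm{d}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cP}{\mathcal{P}}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\supp}{supp}

\begin{document}
\title[Carnot groups admitting Lusin approximation]{A characterization of the Carnot groups admitting Lusin approximation for horizontal curves}
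\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine, in every step, the Carnot groups in which each horizontal curve coincides with a $C^1$ horizontal curve off a set of arbitrarily small measure. They are exactly the groups whose Lie algebra contains no barrier, where a barrier consists of a subalgebra and a linear functional satisfying an explicit polynomial inequality. Barriers also characterize the horizontal vectors that are not pliable. Consequently, Lusin approximation is equivalent to the $C^1$ Whitney extension property for curves, and both can be decided from the structure constants. For metabelian groups and groups of step at most 4, the criterion reduces to positivity of a quadratic form. All complex Carnot groups admit Lusin approximation.
\end{abstract}
\maketitle

\section{Introduction}

In a Carnot group (Definition \ref{Carnot}) one may only travel along horizontal curves (Definition \ref{horizontalcurve}), whose velocities lie in the first layer $V_1$ of the stratified Lie algebra $\fg=V_1\oplus\dots\oplus V_s$. Such curves are in general only absolutely continuous. In Euclidean space this causes little trouble, because an absolutely continuous curve can be made $C^1$ by changing it on a set of small measure. That fact is the reason why Lipschitz curves and $C^1$ curves lead to the same notion of rectifiability. In a Carnot group the modified curve must remain horizontal, which leads to the following property, taken from Le Donne and Speight \cite{LS16}.

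\begin{definition}
A Carnot group $\G$ \emph{admits Lusin approximation for horizontal curves} if to each horizontal curve $\gamma\colon[0,1]\to\G$ and each $\varepsilon>0$ there corresponds a $C^1$ horizontal curve $\Gamma\colon [0,1]\to\G$ with
\[\mathcal{L}^1\{t\in[0,1]\colon \Gamma(t)\neq\gamma(t)\mbox{ or }\Gamma'(t)\neq\gamma'(t)\}<\varepsilon.\]
\end{definition}

Speight \cite{Spe16} proved that Heisenberg groups have this property (see also Zimmerman \cite{Zim18}) and that the Engel group does not. The main theorem of \cite{LS16} states that it holds in all groups of step 2. Juillet and Sigalotti \cite{JS17} extended this to groups in which every horizontal vector is pliable. Here $X\in V_1$ is pliable if the endpoints of $C^1$ small horizontal perturbations of $t\mapsto\exp(tX)$ fill a neighborhood of $\exp(X)$ (Definition \ref{pliable}). They also showed that pliability of all horizontal vectors is equivalent to the $C^1$ Whitney extension property for horizontal curves, and that it can occur in any step. More recently, Speight and Zimmerman proved that approximation is always possible in the pliable directions \cite{SZ25}, that it fails in a strong sense in free Carnot groups of step at least 3 \cite{SZ26a,SZ26b}, and that it holds in the groups of unipotent upper triangular matrices \cite{SZ26b}.

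These results leave two questions. The first is whether pliability is necessary for Lusin approximation. The second is how to recognize either property from the Lie algebra. Pliability is a local controllability condition on an infinite-dimensional space of curves. It has several equivalent formulations in terms of openness or submersivity of maps \cite{JSS26}, but the bracket conditions known to us are either only necessary or only sufficient. In this article we answer both questions for all Carnot groups, by means of the following notion. A subspace of $\fg$ is \emph{graded} if it is the sum of its intersections with the layers, and we write
\[e^{\ad W}X=X+[W,X]+\tfrac12[W,[W,X]]+\dots,\]
which is a finite sum.

\begin{definition}\label{barrier}
Let $X\in V_1$ and $2\leq k\leq s$. Let $\fn\subset\fg$ be a graded subalgebra containing $X$ and $V_k\oplus\dots\oplus V_s$, and let $\lambda\colon\fg\to\R$ be a nonzero linear functional that vanishes on $V_j$ for all $j\neq k$. We call $(\fn,\lambda)$ a \emph{barrier for $X$}, of \emph{degree} $k$, if:
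\begin{itemize}
\item[(B1)] $\lambda([\fn,\fn])=0$,
\item[(B2)] $\lambda(e^{\ad W}X)>0$ whenever $W\in\fg\setminus\fn$ and $e^{\ad W}X\in\fn$.
\end{itemize}
\end{definition}

For example, the Engel algebra has a basis $X,Y,T,Z$ whose nonzero brackets are $[Y,X]=T$ and $[Y,T]=Z$. The span $\fn$ of $X,T,Z$ and the coordinate $\lambda$ along $Z$ form a barrier for $X$, since $\lambda(e^{\ad W}X)=y^2/2$ for $W\in yY+\fn$. Our main result says that barriers are the only obstruction to Lusin approximation.

\begin{theorem}\label{main}
For a Carnot group $\G$ of any step, the following are equivalent:
\begin{enumerate}
\item $\G$ admits Lusin approximation for horizontal curves,
\item every $X\in V_1$ is pliable,
\item no $X\in V_1$ has a barrier.
\end{enumerate}
Moreover, an individual vector $X\in V_1$ is pliable if and only if it has no barrier.
\end{theorem}

The implication from (2) to (1) is \cite[Proposition 5.2]{JS17}. To the best of our knowledge, its converse and the characterization by barriers are new. In combination with \cite[Theorem 1.1]{JS17}, Theorem \ref{main} shows that Lusin approximation and $C^1$ Whitney extension for horizontal curves hold in the same groups. Condition (3) involves finitely many real variables, so it can be decided by an algorithm (Corollary \ref{decidable}). It can also be used by hand. For instance, the degree of a barrier is always odd (Lemma \ref{toplayer}), which gives the theorem of \cite{LS16} at once. We draw the following further consequences. For a linear functional $\mu$ on $V_3$, let
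\[U_\mu=\{Y\in V_1\colon \mu([Y,V_2])=0\}.\]

\begin{theorem}\label{classes}
\mbox{}
\begin{enumerate}
\item Suppose that $\G$ has step at most 4, or that $[\fg,\fg]$ is abelian. Then Lusin approximation for horizontal curves fails in $\G$ if and only if there are a nonzero $\mu\in V_3^*$ and a vector $X$ such that
\begin{equation}\label{quadratic}
X\in U_\mu\quad\mbox{and}\quad \mu([Y,[Y,X]])>0\mbox{ for all }Y\in V_1\setminus U_\mu.
\end{equation}
\item Suppose that $\fg$ is a complex Lie algebra and its layers are complex subspaces. Then $\G$ admits Lusin approximation for horizontal curves.
\item In step 5, and in arbitrarily large step, there are Carnot groups that do not admit Lusin approximation for horizontal curves although all their proper Carnot quotients do.
\end{enumerate}
\end{theorem}

By (2), every Carnot group is a Carnot subgroup of one that has the same step and admits Lusin approximation, namely its complexification. By (3), the bound 4 in (1) is sharp, and no criterion involving only a fixed number of layers can be valid for all groups.

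The main part of the proof of Theorem \ref{main} is the construction of a barrier for a non-pliable vector $X$ (Theorem \ref{barriersexist}). We pass to the first layer in which pliability is lost, and obtain $\lambda$ by separating a convex cone. We then study all functions on $\G$ that restrict to $\lambda$ along the top layer and never decrease along curves with velocity near $X$. Pliability in the lower layers forces such a function to be very flat along any line in direction $X$ on which it is constant. From this we deduce that the lines on which all the normalized functions vanish fill out a subgroup, and this subgroup gives $\fn$.

In the other direction (Theorem \ref{failure}), a barrier provides a function whose derivative in direction $X$ is positive at the nontrivial fixed points of the flow of $X$ on $\exp(\fn)\backslash\G$. All other orbits of this flow are unbounded, which allows us to correct the function so that it is monotone everywhere. A curve along which it decreases across the gaps of a Cantor set then has no $C^1$ approximation.

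Several of the ideas have antecedents. Using a Cantor set against a monotone coordinate is the idea of the Engel counterexample in \cite{Spe16}. Our family of monotone functions and their common zero set are modelled on subsolutions and the Aubry set in weak KAM theory \cite{FS04}. Enlarging a subalgebra inside a semigroup is familiar from control theory \cite{JK81}, and was used in Carnot groups by Le Donne and Moisala \cite{LM20} for semigroups generated by horizontal half-spaces. Condition \eqref{quadratic} is related to their Engel-type algebras, and to the Goh and Legendre conditions for rigid curves \cite{AS96}. Approximation and extension of higher order, which we do not consider, are studied for Heisenberg groups in \cite{CPS21,PSZ23} and for free groups of step 2 in \cite{Shi23}.

\section{Preliminaries}

This section fixes our notation for Carnot groups and horizontal curves, and recalls the notion of pliability.

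\subsection{Carnot groups}

\begin{definition}\label{Carnot}
A connected and simply connected Lie group $\G$ is a \emph{Carnot group} of \emph{step} $s$ if its Lie algebra is given with a decomposition $\fg=V_1\oplus\dots\oplus V_s$ into nonzero \emph{layers} satisfying $[V_1,V_j]=V_{j+1}$ for all $j$, where $V_j=0$ for $j>s$.
\end{definition}

We denote the identity by $e$. The map $\exp\colon\fg\to\G$ is a diffeomorphism, in terms of which the product is given by the Baker--Campbell--Hausdorff formula. In particular, the image of a subalgebra is a closed subgroup. For $g=\exp(W)$ we have $\Ad_g=e^{\ad W}$ and
\begin{equation}\label{conjugate}
g\exp(tX)=\exp(t\Ad_gX)\,g.
\end{equation}

For $r\geq0$, the dilation $\delta_r$ multiplies $V_j$ by $r^j$. It is a Lie algebra homomorphism, and the corresponding homomorphism of $\G$ is also written $\delta_r$. A subspace of $\fg$ is graded if and only if it is invariant under dilations. A vector is \emph{homogeneous of degree} $j$ if it lies in $V_j$, and a function $f$ is \emph{homogeneous of degree} $j$ if $f\circ\delta_r=r^jf$ for all $r>0$. A \emph{Carnot quotient} of $\G$ is a quotient by the subgroup associated with a graded ideal.

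Fix a Euclidean norm $|\cdot|$ on $\fg$. For $W=W_1+\dots+W_s$ with $W_j\in V_j$, put
\[\|W\|=\|\exp(W)\|=\sum_{j=1}^s|W_j|^{1/j}.\]
Then $\|\delta_rg\|=r\|g\|$ and $\|g^{-1}\|=\|g\|$.

\subsection{Horizontal curves}

If a curve $\gamma$ in $\G$ is differentiable at $t$, its \emph{velocity} at $t$ is the vector of $\fg$ obtained by left translating $\gamma'(t)$ to the identity.

\begin{definition}\label{horizontalcurve}
A \emph{horizontal curve} is an absolutely continuous curve $\gamma\colon[a,b]\to\G$ whose velocity $u(t)$ belongs to $V_1$ for almost every $t$. We call $u$ the \emph{control} of $\gamma$.
\end{definition}

Every $u\in L^1([0,T],V_1)$ is the control of a unique horizontal curve starting at $e$, which is $C^1$ if $u$ is continuous. Let $E(u)$ be its endpoint. We use the following standard facts freely.
\begin{itemize}
\item $E$ is continuous on $L^1([0,T],V_1)$, and $\|E(u)\|\leq C\int|u|$.
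\item The $V_1$ component of $\log E(u)$ is $\int u$.
\item The concatenation of $u$ and $v$ has endpoint $E(u)E(v)$.
\item For $r>0$, both $ru$ on $[0,T]$ and $u(\cdot/r)$ on $[0,rT]$ have endpoint $\delta_rE(u)$.
\end{itemize}
Here and below, $C$ is a constant whose value may change from line to line.

By \cite[Lemma 1.40]{FS82}, there are $n$ and $C$ such that every $g\in\G$ is a product $\exp(Y_1)\cdots\exp(Y_n)$ with $Y_i\in V_1$ and $|Y_i|\leq C\|g\|$. Running through these $n$ segments with a speed that vanishes at their ends gives the first part of the next lemma. The second part follows by attaching affine controls at both ends.

\begin{lemma}\label{chow}
Every $g\in\G$ equals $E(u)$ for a continuous $u\colon[0,1]\to V_1$ with $u(0)=u(1)=0$ and $|u|\leq C\|g\|$. If the bound on $|u|$ is dropped, then $u(0)$ and $u(1)$ may be prescribed arbitrarily in $V_1$.
\end{lemma}

\subsection{Pliability}

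For $X\in V_1$ and $\varepsilon,T>0$, let $R^T_\varepsilon=R^T_\varepsilon(X)$ be the set of endpoints $E(u)$ of continuous controls $u\colon[0,T]\to V_1$ satisfying
\[u(0)=u(T)=X\quad\mbox{and}\quad |u-X|<\varepsilon\mbox{ on }[0,T].\]
Each of these sets is bounded, and for $r>0$ we have:
\begin{equation}\label{reach}
\exp(TX)\in R^T_\varepsilon,\qquad R^T_\varepsilon R^{T'}_\varepsilon\subset R^{T+T'}_\varepsilon,\qquad \delta_rR^T_\varepsilon=R^{rT}_\varepsilon.
\end{equation}

\begin{definition}\label{pliable}
A vector $X\in V_1$ is \emph{pliable} if $R^1_\varepsilon(X)$ is a neighborhood of $\exp(X)$ for every $\varepsilon>0$.
\end{definition}

This agrees with the notion of Juillet and Sigalotti. Indeed, \cite[Definition 3.4]{JS17} asks for more, since it allows the final velocity to be prescribed anywhere near $X$. By \cite[Proposition 3.7]{JS17}, it is equivalent to the version that asks for less, in which the final velocity is not prescribed at all.

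The zero vector is pliable by Lemma \ref{chow}. In a group of step 1 every vector is pliable, as the controls $X+(1-\cos2\pi t)Y$ show.

\section{Barriers in non-pliable directions}\label{existence}

The goal of this section is the following theorem, which gives the implication from (3) to (2) in Theorem \ref{main}.

\begin{theorem}\label{barriersexist}
If $X\in V_1$ is not pliable, then $X$ has a barrier.
\end{theorem}

Fix a non-pliable $X$, so that $X\neq0$. Let $k$ be the least integer for which $X$ is not pliable in $\G/\exp(V_{k+1}\oplus\dots\oplus V_s)$. Then $k\geq2$. A barrier in this quotient pulls back to a barrier of the same degree in $\fg$. Hence we may assume throughout this section that
\begin{equation}\label{minimal}
s\geq2,\mbox{ and $X$ is pliable in $\G/\exp(V_s)$ but not in $\G$.}
\end{equation}
Note that $\exp(V_s)$ is central. We proceed in three steps: we find the functional $\lambda$, use it to define a family of monotone functions, and extract the subalgebra $\fn$ from this family.

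\subsection{A semigroup of reachable points}

\begin{lemma}\label{almostreach}
For every $\varepsilon>0$ there are $c,C>0$ with the following property. If $\tau>0$ and $\|x\|\leq c\tau$, then there exist $Z,Z'\in V_s$ with $|Z|,|Z'|\leq C\tau^s$ and
\[\exp(\tau X)\,x\exp(Z)\in R^\tau_\varepsilon,\qquad x\exp(\tau X)\exp(Z')\in R^\tau_\varepsilon.\]
\end{lemma}

\begin{proof}
By dilation we may take $\tau=1$. By \eqref{minimal}, the image of $R^1_\varepsilon$ in $\G/\exp(V_s)$ is a neighborhood of the image of $\exp(X)$. It therefore contains the images of $\exp(X)x$ and $x\exp(X)$ whenever $\|x\|\leq c$, for a suitable $c$. This gives $Z$ and $Z'$, which are bounded because $R^1_\varepsilon$ is bounded.
\end{proof}

\begin{lemma}\label{functional}
There exist $\varepsilon>0$ and a nonzero $\lambda\in V_s^*$ such that the set $S=\bigcup_{T>0}R^T_\varepsilon$ satisfies:
\begin{equation}\label{onesided}
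\mbox{if }T\in\R,\ Z\in V_s\mbox{ and }\exp(TX+Z)\in S,\mbox{ then }\lambda(Z)\geq0.
\end{equation}
\end{lemma}

\begin{proof}
Choose $\eta>0$ such that $R^1_\eta$ is not a neighborhood of $\exp(X)$, and define
\[\Lambda=\{Z\in V_s\colon \exp(TX+Z)\in R^T_\eta\mbox{ for some }T>0\}.\]
By \eqref{reach}, $\Lambda$ is a convex cone containing $0$.

Suppose that $\Lambda=V_s$, and let $c,C$ be given by Lemma \ref{almostreach} for $\eta$. Fix a basis $(Z_i)$ of $V_s$. Every $Z\in V_s$ with $|Z|\leq C$ is a combination of the vectors $\pm Z_i\in\Lambda$ with bounded nonnegative coefficients. Dilating and concatenating the corresponding controls, and then appending a constant control $X$, we find a single $T$ such that $\exp(TX-Z)\in R^T_\eta$ whenever $|Z|\leq C$. Given $x$ with $\|x\|\leq c$, take $Z$ from Lemma \ref{almostreach} with $\tau=1$. Then:
\[\exp((T+1)X)\,x=\exp(TX-Z)\cdot\exp(X)\,x\exp(Z)\in R^{T+1}_\eta.\]
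Dilating by $1/(T+1)$ contradicts the choice of $\eta$. Hence $\Lambda$ is a proper convex cone in a finite-dimensional space, so some nonzero $\lambda\in V_s^*$ is nonnegative on $\Lambda$.

It remains to show that, if $\varepsilon$ is small, $\exp(TX+Z)\in S$ implies $Z\in\Lambda$. Write $\exp(TX+Z)=E(u)$ with $u$ as in the definition of $R^{T'}_\varepsilon$. Since $s\geq2$ we have $TX=\int_0^{T'}u$, so $|T-T'|\leq\varepsilon T'/|X|$. If $\varepsilon<|X|/4$, it follows that $T>0$ and that $\kappa=T'/T-1$ satisfies $|\kappa|\leq2\varepsilon/|X|<1/2$. The conditions
\[\theta(0)=0,\qquad\theta'(t)=1+\kappa(1-\cos(2\pi t/T))\]
define an increasing diffeomorphism $\theta\colon[0,T]\to[0,T']$. The control $v=\theta'\cdot(u\circ\theta)$ has $E(v)=E(u)$, $v(0)=v(T)=X$ and
\[|v-X|\leq\varepsilon+2|\kappa|(|X|+\varepsilon)\leq6\varepsilon.\]
Thus $Z\in\Lambda$, provided also $6\varepsilon<\eta$.
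\end{proof}

Fix $\varepsilon$, $\lambda$ and $S$ as in Lemma \ref{functional}, and extend $\lambda$ by zero to the other layers. By \eqref{reach}, $S$ is a dilation invariant semigroup containing $\exp(tX)$ for all $t>0$.

\subsection{A family of monotone functions}

Let $\cF$ be the set of all functions $F\colon\G\to\R$ such that, for every $g\in\G$:
\begin{align}
F(g\exp(Z))&=F(g)+\lambda(Z)&&\mbox{ if }Z\in V_s,\label{equivariant}\\
F(gy)&\geq F(g)&&\mbox{ if }y\in S.\label{monotone}
\end{align}
No regularity is assumed. If $F\in\cF$, then also $g\mapsto F(ag)$ and $r^{-s}F\circ\delta_r$ belong to $\cF$ for all $a\in\G$ and $r>0$. Define
\[\cF_0=\{F\in\cF\colon F(\exp(tX))=0\mbox{ for all }t\in\R\}.\]

\begin{lemma}\label{nonempty}
The set $\cF_0$ is not empty.
\end{lemma}

\begin{proof}
Define:
\[F(g)=\sup\{\lambda(Z)\colon g=\exp(tX)\,y\exp(Z)\mbox{ with }t\in\R,\ y\in S,\ Z\in V_s\}.\]
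By Lemma \ref{almostreach} with $x=g$ and $\tau$ large, $g$ has at least one such representation. The same lemma gives $\tau>0$ and $Z'\in V_s$ with $y'=g^{-1}\exp(\tau X)\exp(Z')\in S$. For any representation of $g$ as above,
\[\exp((\tau-t)X+Z'-Z)=yy'\in S,\]
so $\lambda(Z)\leq\lambda(Z')$ by \eqref{onesided}. Hence $F$ is finite. Properties \eqref{equivariant} and \eqref{monotone} hold because $\exp(V_s)$ is central and $S$ is a semigroup. If $g\in\exp(\R X)$, then every representation has $\lambda(Z)\leq0$ by \eqref{onesided}, and there is one with $y=\exp(X)$ and $Z=0$. Hence $F(g)=0$.
\end{proof}

We say that $g\in\G$ is \emph{stationary} for $F\in\cF$ if $t\mapsto F(g\exp(tX))$ is constant on $\R$. The next lemma is the key estimate. It shows that the change of $F$ along a curve of stationary points does not depend on $F$.

\begin{lemma}\label{flat}
There is a constant $C$ such that the following hold for every $F\in\cF$.
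\begin{enumerate}
\item If $g$ is stationary for $F$, then $|F(gx)-F(g)|\leq C\|x\|^s$ for all $x\in\G$.
\item Let $\alpha$ be a $C^1$ curve in $\G$, not necessarily horizontal, with velocity $\xi$. If every $\alpha(t)$ is stationary for $F$, then $F\circ\alpha$ is differentiable and $(F\circ\alpha)'=\lambda(\xi)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), assume $x\neq e$ and apply Lemma \ref{almostreach} to $x$ and to $x^{-1}$, with $\tau=\|x\|/c$. We obtain $Z,Z'\in V_s$ of norm at most $C\|x\|^s$ such that
\[y=\exp(\tau X)\,x\exp(Z)\in S,\qquad y'=x^{-1}\exp(\tau X)\exp(Z')\in S.\]
Using \eqref{equivariant}, \eqref{monotone} and stationarity gives:
\begin{align*}
F(g)=F(g\exp(-\tau X))&\leq F(g\exp(-\tau X)y)=F(gx)+\lambda(Z),\\
F(gx)&\leq F(gxy')=F(g)+\lambda(Z').
\end{align*}
These two inequalities prove (1).

For (2), fix $t$ and write $\alpha(t)^{-1}\alpha(t+h)=\exp(W_h)\exp(Z_h)$ with $W_h\in V_1\oplus\dots\oplus V_{s-1}$ and $Z_h\in V_s$. Then $W_h+Z_h=h\xi(t)+o(h)$ as $h\to0$. In particular
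\[\|W_h\|^s=O(|h|^{s/(s-1)})=o(h).\]
By \eqref{equivariant} and (1),
\[F(\alpha(t+h))-F(\alpha(t))=\lambda(Z_h)+o(h)=h\lambda(\xi(t))+o(h).\qedhere\]
\end{proof}

Taking $g=e$ in Lemma \ref{flat}(1) shows that $|F(x)|\leq C\|x\|^s$ for all $F\in\cF_0$. Hence the functions
\[F^+(g)=\sup_{F\in\cF_0}F(g),\qquad F^-(g)=\inf_{F\in\cF_0}F(g)\]
are finite. Both belong to $\cF_0$, since the defining conditions pass to suprema and infima.

\subsection{A maximal subalgebra}

Define
\[A=\{a\in\G\colon F(a\exp(tX))=0\mbox{ for all }F\in\cF_0\mbox{ and }t\in\R\}.\]
Equivalently, $a\in A$ if and only if the operation $F\mapsto F(a\,\cdot)$ maps $\cF_0$ into itself. Thus $A$ is a semigroup. It contains $\exp(\R X)$, and it is dilation invariant because $F\mapsto r^{-s}F\circ\delta_r$ preserves $\cF_0$.

Among the graded subalgebras $\fh$ with $X\in\fh$ and $\exp(\fh)\subset A$, fix one of largest dimension, and let $H=\exp(\fh)$. If $a\in H$ then both $a$ and $a^{-1}$ lie in $A$, so $F\mapsto F(a\,\cdot)$ is a bijection of $\cF_0$. Consequently:
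\begin{equation}\label{invariant}
F^\pm(ag)=F^\pm(g)\qquad\mbox{for all }a\in H\mbox{ and }g\in\G.
\end{equation}

\begin{claim}\label{enlarge}
The following statements hold.
\begin{enumerate}
\item If $g\in\G$ and $\Ad_gX\in\fh$, then $g\in A\exp(V_s)$.
\item If $W\in\fg$ is homogeneous, $\lambda(W)=0$ and $[W,\fh]\subset\fh$, then $W\in\fh$.
\end{enumerate}
\end{claim}

\begin{proof}
Suppose $\alpha\colon[0,1]\to\G$ is a $C^1$ curve with velocity $\xi$, such that $\alpha(0)=e$ and $\Ad_{\alpha(r)}X\in\fh$ for all $r$. By \eqref{conjugate} and \eqref{invariant}, every $\alpha(r)$ is stationary for both $F^+$ and $F^-$. By Lemma \ref{flat}(2), both functions take the value $\int_0^1\lambda(\xi)$ at $\alpha(1)$, and hence on $\alpha(1)\exp(\R X)$. Every $F\in\cF_0$ lies between them, so:
\begin{equation}\label{squeeze}
F(\alpha(1)\exp(tX))=\int_0^1\lambda(\xi)\qquad\mbox{for all }F\in\cF_0\mbox{ and }t\in\R.
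\end{equation}

For (1), take $\alpha(r)=\delta_rg$. This curve is polynomial in exponential coordinates, and $\Ad_{\delta_rg}X=r^{-1}\delta_r(\Ad_gX)\in\fh$ for $r>0$ because $\fh$ is graded. If $Z\in V_s$ is chosen with $\lambda(Z)=\int_0^1\lambda(\xi)$, then \eqref{squeeze} and \eqref{equivariant} give $g\exp(-Z)\in A$.

For (2), take $\alpha(r)=\exp(r\tau W)$ with $\tau\in\R$. Then $\Ad_{\alpha(r)}X\in\fh$ and $\lambda(\xi)=0$, so \eqref{squeeze} gives $\exp(\tau W)\in A$. Now $\fh+\R W$ is a graded subalgebra in which $\fh$ is an ideal, so
\[\exp(\fh+\R W)=H\exp(\R W)\subset A.\]
By maximality, $W\in\fh$.
\end{proof}

\begin{claim}\label{group}
We have $A=H$ and $\lambda(\fh)=0$.
\end{claim}

\begin{proof}
Let $\fa\subset\fg$ be the linear span of all velocities of all $C^1$ curves $[0,1]\to\G$ with image in $A$. Clearly $\fh\subset\fa$, and $\fa$ is graded because $A$ is dilation invariant. Every point of $A$ is stationary for $F^+$, and $F^+=0$ on $A$. Hence $\lambda(\fa)=0$ by Lemma \ref{flat}(2). If $\alpha$ is a curve in $A$ with velocity $\xi$ and $a\in H$, then $t\mapsto\alpha(t)a^{-1}$ is a curve in $A$ with velocity $\Ad_a\xi$. Thus $\fa$ is invariant under $\Ad_a$ for all $a\in H$, which gives $[\fh,\fa]\subset\fa$.

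Suppose $\fa\neq\fh$, and choose a homogeneous $W\in\fa\setminus\fh$ of largest possible degree. The bracket of $W$ with a homogeneous element of $\fh$ lies in $\fa$ and has larger degree, so it lies in $\fh$. Claim \ref{enlarge}(2) then gives $W\in\fh$, a contradiction. Hence $\fa=\fh$, and in particular $\lambda(\fh)=0$.

Finally, let $a\in A$. The curve $r\mapsto\delta_ra$, $0\leq r\leq1$, lies in $A$, so its velocity lies in $\fh$. As it starts at $e$, it remains in $H$. Therefore $a\in H$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{barriersexist}]
Let $\fn=\fh+V_s$. We show that $(\fn,\lambda)$ is a barrier of degree $s$ for $X$. Since $V_s$ is central, $\fn$ is a graded subalgebra and $[\fn,\fn]\subset\fh$. Hence (B1) follows from Claim \ref{group}.

Fix $Z\in V_s$ with $\lambda(Z)=1$. Claim \ref{enlarge}(2) gives $V_s\cap\ker\lambda\subset\fh$, so $\fn=\fh\oplus\R Z$. Suppose that $g=\exp(W)$ satisfies $\Ad_gX\in\fn$. Then $\Ad_gX=\xi+bZ$ with $\xi\in\fh$ and $b=\lambda(e^{\ad W}X)$. By \eqref{conjugate}, \eqref{equivariant} and \eqref{invariant},
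\[F^+(g\exp(tX))=F^+(\exp(t\xi)\,g\exp(tbZ))=F^+(g)+tb.\]
Thus $b\geq0$ by \eqref{monotone}. If $b=0$, then Claims \ref{enlarge}(1) and \ref{group} give $g\in H\exp(V_s)=\exp(\fn)$, that is, $W\in\fn$. This proves (B2).
\end{proof}

\section{Failure of Lusin approximation in directions with a barrier}

We now show that a barrier for $X$ prevents approximation on any set of positive measure, for a suitable curve moving in direction $X$.

\begin{theorem}\label{failure}
Suppose $X\in V_1$ has a barrier. Then $X$ is not pliable. Moreover, let $K\subset[0,1]$ be compact and nowhere dense, with $0,1\in K$. Then there is a horizontal curve $\gamma\colon[0,1]\to\G$, whose control is bounded and equals $X$ on $K$, such that
\[\mathcal{L}^1\{t\in K\colon\Gamma(t)=\gamma(t)\}=0\]
for every $C^1$ horizontal curve $\Gamma\colon[0,1]\to\G$.
\end{theorem}

In this section $\G$ is again an arbitrary Carnot group. Fix a barrier $(\fn,\lambda)$ of degree $k$ for $X$, and let $N=\exp(\fn)$. We introduce coordinates adapted to $N$, use them to build a function that is monotone in all directions near $X$, and then construct $\gamma$.

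\subsection{Coordinates adapted to a barrier}

Choose a graded subspace $\fm$ with $\fg=\fn\oplus\fm$. It is nonzero by (B1), since $V_k\subset[\fg,\fg]$. For $\nu\in\fn$ and $m\in\fm$, the $V_j$ component of $\log(\exp(\nu)\exp(m))$ is $\nu_j+m_j$ plus a polynomial in components of lower degree. Solving layer by layer, we see that each $g\in\G$ can be written uniquely as
\[g=\exp(\nu(g))\exp(\pi(g)),\qquad\nu(g)\in\fn,\quad\pi(g)\in\fm,\]
where $\nu$ and $\pi$ are polynomial maps that commute with dilations. Let $z=\lambda\circ\nu$, which is homogeneous of degree $k$. By (B1) and the Baker--Campbell--Hausdorff formula:
\begin{equation}\label{cocycle}
\pi(ng)=\pi(g)\quad\mbox{and}\quad z(ng)=z(n)+z(g)\qquad\mbox{for }n\in N,\ g\in\G.
\end{equation}

For $Y\in V_1$, define a polynomial vector field $\widehat Y$ and a polynomial $p_Y$ on $\fm$ by
\[\widehat Y(m)=\frac{\mathrm{d}}{\mathrm{d}t}\Big|_{t=0}\pi(\exp(m)\exp(tY)),\qquad p_Y(m)=\frac{\mathrm{d}}{\mathrm{d}t}\Big|_{t=0}z(\exp(m)\exp(tY)).\]
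Both depend linearly on $Y$. The polynomial $p_Y$ is homogeneous of degree $k-1$, and so is $\widehat Yf$ whenever $f$ is smooth on $\fm\setminus\{0\}$ and homogeneous of degree $k$. By \eqref{cocycle}, a $C^1$ horizontal curve $\Gamma$ with velocity $Y$ at time $t$ satisfies:
\begin{equation}\label{motion}
(\pi\circ\Gamma)'(t)=\widehat Y(\pi(\Gamma(t))),\qquad(z\circ\Gamma)'(t)=p_Y(\pi(\Gamma(t))).
\end{equation}

In particular, the flow of $\widehat X$ is $\Phi_t(m)=\pi(\exp(m)\exp(tX))$. It is a polynomial in $t$ of degree at most $s$, and $\delta_r\circ\Phi_t=\Phi_{rt}\circ\delta_r$. Let $\Omega\subset\fm$ be the set of zeros of $\widehat X$, or equivalently of fixed points of the flow. By \eqref{conjugate}, $m\in\Omega$ if and only if $e^{\ad m}X\in\fn$, and in that case $p_X(m)=\lambda(e^{\ad m}X)$. Thus $0\in\Omega$, and (B2) gives:
\begin{equation}\label{positive}
p_X>0\quad\mbox{on }\Omega\setminus\{0\}.
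\end{equation}

\subsection{A monotone function}

\begin{lemma}\label{corrector}
There is a continuous $f\colon\fm\to\R$, homogeneous of degree $k$ and smooth on $\fm\setminus\{0\}$, such that $p_X+\widehat Xf>0$ on $\fm\setminus\{0\}$.
\end{lemma}

\begin{proof}
For $\varphi\in C_c^\infty(\fm\setminus\{0\})$ and $j\geq1$, define
\[I_j\varphi(m)=\int_0^\infty\varphi(\delta_rm)\,r^{-j-1}\dd r.\]
This function is smooth on $\fm\setminus\{0\}$ and homogeneous of degree $j$, hence continuous on $\fm$. The identity $\delta_r\circ\Phi_t=\Phi_{rt}\circ\delta_r$ gives
\begin{equation}\label{intertwine}
\widehat X(I_k\varphi)=I_{k-1}(\widehat X\varphi)\quad\mbox{on }\fm\setminus\{0\}.
\end{equation}

Let $\Sigma=\{m\in\fm\colon\|m\|=1\}$. By \eqref{positive}, the compact set $\Sigma\cap\{p_X\leq0\}$ does not meet $\Omega$. Choose a nonnegative $\psi\in C_c^\infty(\fm\setminus\Omega)$ that is positive on this set. Then $I_{k-1}\psi$ is nonnegative, and positive on the same set. After multiplying $\psi$ by a large constant, compactness of $\Sigma$ gives $b>0$ such that
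\begin{equation}\label{margin}
p_X+I_{k-1}\psi\geq2b\quad\mbox{on }\Sigma.
\end{equation}
We will write $\psi$ as a derivative along $\widehat X$, up to a bounded error supported far from the origin. Since $k\geq2$, we can fix $\rho>0$ so large that
\begin{equation}\label{tail}
s\,(\max\psi)\int_\rho^\infty r^{-k}\dd r\leq b.
\end{equation}

By equivalence of norms, $|q'(0)|\leq C\max_{0\leq i\leq s}|q(i)|$ for all polynomials $q\colon\R\to\fm$ of degree at most $s$, the maximum being over integers $i$. Taking $q(t)=\Phi_{tT}(m)$ gives
\[T|\widehat X(m)|\leq C\max_{0\leq i\leq s}|\Phi_{iT}(m)|.\]
On $\supp\psi$, the function $|\widehat X|$ has a positive lower bound and $\Phi_0(m)=m$ is bounded. Hence we can fix $T$ so large that the open sets
\[O_i=\{m\in\fm\colon\|\Phi_{iT}(m)\|>\rho\},\qquad1\leq i\leq s,\]
cover $\supp\psi$. Use a partition of unity to write $\psi=\psi_1+\dots+\psi_s$, with $\psi_i$ smooth, $0\leq\psi_i\leq\psi$ and $\supp\psi_i\subset O_i$. Define
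\[\varphi=\sum_{i=1}^s\int_0^{iT}\psi_i\circ\Phi_{-t}\dd t.\]
This function is smooth and supported in the compact set $\bigcup_{0\leq t\leq sT}\Phi_t(\supp\psi)$, which does not contain the fixed point $0$. Moreover,
\[\widehat X\varphi=\psi-\omega,\qquad\mbox{where }\omega=\sum_{i=1}^s\psi_i\circ\Phi_{-iT}.\]
We have $0\leq\omega\leq s\max\psi$, and $\omega(m)=0$ when $\|m\|\leq\rho$ by the definition of $O_i$. Thus \eqref{tail} gives $I_{k-1}\omega\leq b$ on $\Sigma$. Let $f=I_k\varphi$. By \eqref{intertwine} and \eqref{margin},
\[p_X+\widehat Xf=p_X+I_{k-1}\psi-I_{k-1}\omega\geq b\quad\mbox{on }\Sigma.\]
The lemma follows by homogeneity.
\end{proof}

\begin{proposition}\label{lyapunov}
There are $\varepsilon>0$ and a continuous $F\colon\G\to\R$ such that:
\begin{enumerate}
\item $F(e)=0$ and $F(\exp(\xi)g)=\lambda(\xi)+F(g)$ for all $\xi\in\fn$ and $g\in\G$,
\item $F\circ\Gamma$ is nondecreasing for every $C^1$ horizontal curve $\Gamma$ whose control satisfies $|u-X|<\varepsilon$.
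\end{enumerate}
\end{proposition}

\begin{proof}
Take $f$ from Lemma \ref{corrector} and let $F=z+f\circ\pi$. Then (1) follows from \eqref{cocycle}. Since $F$ is continuous and homogeneous of degree $k$, we have $|F(x)|\leq C\|x\|^k$. By compactness of $\Sigma$ and homogeneity, there is $\varepsilon>0$ such that $p_Y+\widehat Yf>0$ on $\fm\setminus\{0\}$ whenever $|Y-X|<\varepsilon$.

Let $\Gamma$ be as in (2). If $\Gamma(t)\notin N$, then $\pi(\Gamma(t))\neq0$ and \eqref{motion} gives $(F\circ\Gamma)'(t)>0$. If $\Gamma(t)\in N$, then (1) gives
\[|F(\Gamma(t+h))-F(\Gamma(t))|=|F(\Gamma(t)^{-1}\Gamma(t+h))|\leq C|h|^k,\]
so $(F\circ\Gamma)'(t)=0$. Thus $F\circ\Gamma$ has a nonnegative derivative at every point, which proves (2).
\end{proof}

\subsection{A curve with no smooth approximation}

\begin{proof}[Proof of Theorem \ref{failure}]
Let $\varepsilon$ and $F$ be as in Proposition \ref{lyapunov}, and fix $Z\in V_k\subset\fn$ with $\lambda(Z)=1$. We have $F\geq0$ on $R^1_\varepsilon(X)$, whereas $F(\exp(X-\tau Z))=-\tau$ for every $\tau>0$. Hence $X$ is not pliable.

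Use Lemma \ref{chow} to choose a continuous $w\colon[0,1]\to V_1$ with $E(w)=\exp(-Z)$. Let $(a_l,b_l)$ be the components of $[0,1]\setminus K$, and let $\gamma$ be the horizontal curve starting at $e$ with control
\[u(t)=\begin{cases}X&\mbox{if }t\in K,\\ w\big(\frac{t-a_l}{b_l-a_l}\big)&\mbox{if }t\in(a_l,b_l).\end{cases}\]
We claim that
\begin{equation}\label{decrease}
F(\gamma(t))=-\sum_{l\colon b_l\leq t}(b_l-a_l)^k\qquad\mbox{for }t\in K.
\end{equation}
Let $u_n$ equal $u$ on the first $n$ intervals $(a_l,b_l)$ and $X$ elsewhere, and let $\gamma_n$ be the corresponding curve. For $t\in K$, the point $\gamma_n(t)$ is a finite product of elements of $\exp(\R X)$ and of the elements $\exp(-(b_l-a_l)^kZ)$ with $l\leq n$ and $b_l\leq t$. By Proposition \ref{lyapunov}(1), formula \eqref{decrease} holds for $\gamma_n$ with the sum restricted to $l\leq n$. Since $u_n\to u$ in $L^1$ and $F$ is continuous, \eqref{decrease} follows. As $K$ is nowhere dense, any two of its points are separated by some $(a_l,b_l)$. Hence $F\circ\gamma$ is strictly decreasing on $K$.

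Suppose that $\Gamma$ is a $C^1$ horizontal curve for which $B=\{t\in K\colon\Gamma(t)=\gamma(t)\}$ has positive measure. Choose a non-isolated point $t_0$ of $B$ at which $\gamma$ is differentiable with velocity $X$. Then $\Gamma$ also has velocity $X$ at $t_0$, so its control is within $\varepsilon$ of $X$ on a neighborhood of $t_0$. By Proposition \ref{lyapunov}(2), $F\circ\Gamma$ is nondecreasing near $t_0$. This is impossible, because $F\circ\Gamma=F\circ\gamma$ is strictly decreasing on $B$.
\end{proof}

\section{Lusin approximation in general Carnot groups}

To finish the proof of Theorem \ref{main} we need approximation in pliable directions. This is due to Juillet and Sigalotti \cite{JS17} when all directions are pliable, and the directional form is due to Speight and Zimmerman \cite{SZ25}. We include a short proof for completeness. It follows the scheme of \cite{Spe16,LS16,JS17}, interpolating in the gaps of a compact set.

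\begin{proposition}\label{approximation}
Let $\gamma\colon[0,1]\to\G$ be a horizontal curve with control $u$, and let $D\subset[0,1]$ be a measurable set such that $u(t)$ is pliable for all $t\in D$. For every $\varepsilon>0$ there is a $C^1$ horizontal curve $\Gamma\colon[0,1]\to\G$ with
\[\mathcal{L}^1\{t\in D\colon\Gamma(t)\neq\gamma(t)\mbox{ or }\Gamma'(t)\neq\gamma'(t)\}<\varepsilon.\]
\end{proposition}

\begin{proof}
We may assume $\mathcal{L}^1(D)>0$. The theorems of Lebesgue, Egorov and Lusin provide a nonempty compact set $K\subset D\cap(0,1)$ such that $\mathcal{L}^1(D\setminus K)<\varepsilon$, the restriction $u|_K$ is continuous, and
\begin{equation}\label{lebesgue}
\frac1h\int_t^{t+h}|u-u(t)|\to0\quad\mbox{as }h\downarrow0,\mbox{ uniformly for }t\in K.
\end{equation}
Let $J=[\min K,\max K]$, let $(a_l,b_l)$ be the components of $J\setminus K$, and put $h_l=b_l-a_l$. The control $u_l(t)=u(a_l+h_lt)$ on $[0,1]$ has endpoint
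\[g_l=\delta_{1/h_l}(\gamma(a_l)^{-1}\gamma(b_l)).\]
Let $\eta_l$ be the infimum of $\sup|v-u(a_l)|$ over all continuous $v\colon[0,1]\to V_1$ with
\begin{equation}\label{boundary}
v(0)=u(a_l),\qquad v(1)=u(b_l),\qquad E(v)=g_l.
\end{equation}
It is finite by Lemma \ref{chow}.

We claim that $\eta_l\to0$ if there are infinitely many gaps. Since $u(K)$ is compact, it suffices to prove this along any subsequence on which $u(a_l)$ converges to some $X\in u(K)$. Along such a subsequence $u(b_l)\to X$. Also $u_l\to X$ in $L^1$ by \eqref{lebesgue}, so $g_l\to\exp(X)$. Let $x_l$ and $y_l$ be the endpoints of the affine controls on $[0,1/3]$ going from $u(a_l)$ to $X$ and from $X$ to $u(b_l)$, respectively. Then $x_l^{-1}g_ly_l^{-1}\to\exp(X/3)$. Given $\eta>0$, pliability of $X$ and \eqref{reach} show that $x_l^{-1}g_ly_l^{-1}\in R^{1/3}_\eta(X)$ for large $l$. Concatenating the three controls gives $\eta_l\leq2\eta$ for large $l$, proving the claim.

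Choose $v_l$ satisfying \eqref{boundary} with $|v_l-u(a_l)|\leq\eta_l+1/l$. Define $v=u$ on $K$ and $v(t)=v_l((t-a_l)/h_l)$ on $(a_l,b_l)$, and extend $v$ by constants from $J$ to $[0,1]$. The extension of $u|_K$ to $J$ that is affine in each gap is continuous. It differs from $v$ by a sum of continuous functions, each vanishing outside one gap, whose supremum norms tend to $0$. Hence $v$ is continuous.

Let $\Gamma$ be the $C^1$ horizontal curve with control $v$ that agrees with $\gamma$ at $\min K$. Replacing $u$ by $v$ in only the first $n$ gaps does not change the values of $\gamma$ on $K$, by \eqref{boundary}. These modified controls converge to $v$ in $L^1(J,V_1)$, so $\Gamma=\gamma$ on $K$. It follows that $\Gamma'=\gamma'$ almost everywhere on $K$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Theorems \ref{barriersexist} and \ref{failure}, a horizontal vector is pliable if and only if it has no barrier. In particular (2) and (3) are equivalent. Proposition \ref{approximation} with $D=[0,1]$ shows that (2) implies (1). Theorem \ref{failure}, applied with a Cantor set $K$ of positive measure, shows that (1) implies (3).
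\end{proof}

\begin{corollary}\label{decidable}
In any Carnot group the pliable vectors form a semialgebraic subset of $V_1$. For fixed dimensions of the layers, the structure constants of the groups admitting Lusin approximation for horizontal curves form a semialgebraic set. There is an algorithm that decides whether a Carnot group admits this approximation, given rational structure constants in a basis of homogeneous vectors.
\end{corollary}

\begin{proof}
A graded subspace is the kernel of a linear map $\fg\to\fg$ preserving each layer. The conditions in Definition \ref{barrier} can therefore be expressed by polynomial equations and inequalities with rational coefficients, with quantifiers over finitely many real variables. The free variables are $X$ and the structure constants. All three statements now follow from Theorem \ref{main} and Tarski's effective elimination of quantifiers over the real numbers \cite{Tar51}.
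\end{proof}

\section{Lusin approximation in particular classes of Carnot groups}

It remains to prove Theorem \ref{classes}. In view of Theorem \ref{main}, this is a question about Lie algebras alone. We start with a restriction that every barrier satisfies.

\begin{lemma}\label{toplayer}
Let $(\fn,\lambda)$ be a barrier of degree $k$ for $X$, and let $j$ be the largest index with $V_j\not\subset\fn$. Then $k=qj+1$ for an even integer $q\geq2$. Moreover, for $W\in V_j$,
\[\lambda((\ad W)^qX)\geq0,\mbox{ with equality if and only if }W\in\fn.\]
\end{lemma}

\begin{proof}
The index $j$ exists because $\fn\neq\fg$ by (B1). Let $W\in V_j\setminus\fn$. For $i\geq1$ we have $(\ad W)^iX\in V_{ij+1}\subset\fn$. Hence (B2) applies to $W$ and $-W$, and gives $\lambda(e^{\pm\ad W}X)>0$. Since $\lambda$ only sees the layer $V_k$, this forces $k=qj+1$ with $q$ even and $\lambda((\ad W)^qX)>0$. If $W\in\fn$, then $\lambda((\ad W)^qX)=0$ by (B1).
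\end{proof}

Thus there are no barriers in step 2, and a group of even step $s$ admits Lusin approximation whenever $\G/\exp(V_s)$ does, by the reduction at the start of Section \ref{existence}. The lemma also shows that $X$ is pliable if each layer is spanned by vectors $W$ with $[W,[W,X]]=0$. Applied to elementary matrices, this recovers the result of \cite{SZ26b} on unipotent upper triangular matrices.

\subsection{Groups of step at most 4 and metabelian groups}

\begin{proof}[Proof of Theorem \ref{classes}(1)]
We show that $X\in V_1$ has a barrier if and only if \eqref{quadratic} holds for some nonzero $\mu\in V_3^*$.

Suppose \eqref{quadratic} holds. Extend $\mu$ by zero to the other layers and let $\fn=U_\mu\oplus[\fg,\fg]$. Then (B1) holds by the definition of $U_\mu$. If $W\notin\fn$ has components $W_j\in V_j$, then $W_1\notin U_\mu$ and
\[\mu(e^{\ad W}X)=\mu([W_2,X])+\tfrac12\mu([W_1,[W_1,X]])=\tfrac12\mu([W_1,[W_1,X]])>0.\]
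Hence $(\fn,\mu)$ is a barrier for $X$.

Conversely, let $(\fn,\lambda)$ be a barrier of degree $k$ for $X$, and let $j$ be as in Lemma \ref{toplayer}. If $s\leq4$, then $k=3$ and $j=1$. If $[\fg,\fg]$ is abelian, then $(\ad W)^2X=0$ for all $W\in[\fg,\fg]$, so again $j=1$. In either case $\fn=U\oplus[\fg,\fg]$ for a proper subspace $U\subset V_1$ containing $X$, and
\[P(Y):=\lambda((\ad Y)^{k-1}X)>0\qquad\mbox{for }Y\in V_1\setminus U.\]
If $k=3$, then $\mu=\lambda|_{V_3}$ has $U\subset U_\mu$ by (B1), so \eqref{quadratic} holds.

We may now assume that $[\fg,\fg]$ is abelian, so that the operators $\ad Y$, $Y\in V_1$, commute on $[\fg,\fg]$. Let $M$ be the space of $\mu\in V_3^*$ with $\mu([U,V_2])=0$. For $\mu\in M$, the bilinear form
\[B_\mu(Y,Y')=\mu([Y,[Y',X]])\]
on $V_1$ is symmetric, by the Jacobi identity and $X\in U$. It vanishes when $Y\in U$, so it descends to $V_1/U$. If some $B_\mu$ is positive definite on $V_1/U$, then $\mu\neq0$ and \eqref{quadratic} holds.

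Suppose there is no such $\mu$. Then a hyperplane containing the linear space $\{B_\mu\colon\mu\in M\}$ misses the open cone of positive definite forms. Its normal is a nonzero semidefinite tensor. Diagonalizing it gives vectors $Y_1,\dots,Y_n\in V_1$, with $n\geq1$, that are linearly independent modulo $U$ and satisfy
\begin{equation}\label{trace}
\sum_{i=1}^nB_\mu(Y_i,Y_i)=0\qquad\mbox{for all }\mu\in M.
\end{equation}
For any $T_1,\dots,T_{k-3}\in V_1$, the functional $\lambda\circ\ad T_1\circ\dots\circ\ad T_{k-3}$ on $V_3$ belongs to $M$, by commutativity and (B1). Hence the multilinear form $\lambda(\ad T_1\cdots\ad T_{k-1}X)$ is symmetric in its last two arguments. By commutativity it is symmetric in its first $k-2$ arguments, so it is fully symmetric. Writing $\mu(Y)=\lambda\circ(\ad Y)^{k-3}\in M$ and using \eqref{trace}, we obtain:
\[\sum_{i=1}^n\partial_{Y_i}^2P(Y)=(k-1)(k-2)\sum_{i=1}^nB_{\mu(Y)}(Y_i,Y_i)=0.\]
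Thus $x\mapsto P(x_1Y_1+\dots+x_nY_n)$ is harmonic on $\R^n$, vanishes at $0$ and is positive elsewhere. This contradicts the mean value property.
\end{proof}

\subsection{Complex groups}

\begin{proof}[Proof of Theorem \ref{classes}(2)]
Suppose that $(\fn,\lambda)$ is a barrier for some $X$. Take $j$ and $q$ from Lemma \ref{toplayer}, let $W\in V_j\setminus\fn$, and choose $\zeta\in\mathbb{C}$ with $\zeta^q=-1$. Then $\zeta W\in V_j$ and
\[\lambda((\ad(\zeta W))^qX)=-\lambda((\ad W)^qX)<0,\]
contrary to that lemma. Hence there are no barriers.
\end{proof}

\subsection{Obstructions of arbitrarily large degree}

\begin{proof}[Proof of Theorem \ref{classes}(3)]
Let $\sigma\geq2$ and let $d$ be the least common multiple of $2,4,\dots,2\sigma$. We construct an example of step $d+1$, which equals 5 when $\sigma=2$.

By Theorem \ref{classes}(2), there is a Carnot group $\G_0$ of step $\sigma$ whose Lie algebra $\fg_0=V_1^0\oplus\dots\oplus V_\sigma^0$ has no barriers. Let $\cP_i$ be the space of real polynomials on $\G_0$ that are homogeneous of degree $i$, and let $\cP=\cP_0\oplus\dots\oplus\cP_d$. Elements of $\fg_0$ act on $\cP$ as left-invariant vector fields. We have:
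\begin{equation}\label{onto}
W\cP_{i+j}=\cP_i\qquad\mbox{for every nonzero }W\in V_j^0\mbox{ and }i\geq0.
\end{equation}
Indeed, $W=\partial_t$ in the homogeneous polynomial coordinates $(m,t)\mapsto\exp(m)\exp(tW)$, where $m$ ranges over a graded complement of $\R W$.

Let $\fg=\fg_0\ltimes\cP$, where $\cP$ is an abelian ideal and $[W,P]=WP$. By \eqref{onto}, the layers
\[V_j=V_j^0\oplus\cP_{d+1-j},\qquad1\leq j\leq d+1,\]
define a Carnot group $\G$ of step $d+1$.

We first exhibit a barrier. For $W_j\in V_j^0$, let $P(\exp(W_1+\dots+W_\sigma))=\sum_j|W_j|^{d/j}$. Each exponent is even, so $P\in\cP_d\subset V_1$. Let $\lambda$ vanish on $\fg_0$ and be evaluation at $e$ on $\cP$. For $W\in\fg_0\setminus\{0\}$ and $Q\in\cP$, Taylor's formula gives
\[\lambda(e^{\ad(W+Q)}P)=P(\exp(W))>0.\]
Hence $(\cP,\lambda)$ is a barrier of degree $d+1$ for $P$, and Lusin approximation fails in $\G$.

We next show that there is no barrier of degree $k\leq d$. Suppose that $(\fn,\lambda)$ is such a barrier for $X=Y+P$, where $Y\in V_1^0$ and $P\in\cP_d$ are now arbitrary. Let $i=d+1-k$, so that $V_k=V_k^0\oplus\cP_i$.

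\begin{case}
Suppose $\lambda(\cP_i)=0$, so that $\lambda(\cP)=0$. If $\cP\not\subset\fn$, choose $Q\in\cP_l\setminus\fn$ with $l$ as small as possible. Then $e^{\ad Q}X=X-YQ$ lies in $\fn\cap\ker\lambda$, contradicting (B2). Hence $\cP\subset\fn$. For $W\in\fg_0$ we have $e^{\ad W}X-e^{\ad W}Y\in\cP$, so $(\fn\cap\fg_0,\lambda|_{\fg_0})$ is a barrier for $Y$ in $\fg_0$. This contradicts the choice of $\G_0$.
\end{case}

\begin{case}
Suppose $\lambda(\cP_i)\neq0$. By Lemma \ref{toplayer}, $\cP_{i+1}\subset V_{k-1}\subset\fn$. Thus (B1) gives $\lambda(Y\cP_{i+1})=0$, and $Y=0$ by \eqref{onto}. Now $X$ commutes with $\cP$, so (B2) forces $\cP\subset\fn$.

Let $j\leq\min\{\sigma,k-1\}$ and let $W\in V_j^0$ be nonzero. Then $i+j\leq d$, and $\lambda([W,\cP_{i+j}])\neq0$ by \eqref{onto}. Hence $W\notin\fn$ by (B1). Since $e^{\pm\ad W}X\in\cP\subset\fn$, condition (B2) gives $\lambda(e^{\pm\ad W}X)>0$. As in Lemma \ref{toplayer}, it follows that $2j$ divides $k-1$. This excludes $j=k-1$, so $\sigma<k-1$ and $2j$ divides $k-1$ for all $j\leq\sigma$. Therefore $d$ divides $k-1$, contradicting $2\leq k\leq d$.
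\end{case}

A barrier in $\fg/V_{d+1}$ would pull back to a barrier of degree at most $d$ in $\fg$. Hence $\G/\exp(V_{d+1})$ admits Lusin approximation. The center of $\fg$ is the line $V_{d+1}=\cP_0$, because $\fg_0$ acts faithfully on $\cP$ and only constants are annihilated by all of $\fg_0$. Every nonzero ideal of a nilpotent Lie algebra meets the center nontrivially, so every proper Carnot quotient of $\G$ is a Carnot quotient of $\G/\exp(V_{d+1})$. Lusin approximation passes to Carnot quotients by \cite[Theorem 4.1]{LS16}, and the proof is complete.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AS96} A. A. Agrachev and A. V. Sarychev, \emph{Abnormal sub-Riemannian geodesics: Morse index and rigidity}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 13 (1996), 635--690.

\bibitem{CPS21} M. Capolli, A. Pinamonti and G. Speight, \emph{A $C^m$ Lusin approximation theorem for horizontal curves in the Heisenberg group}, Calc. Var. Partial Differential Equations 60 (2021), Paper No. 49.

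\bibitem{FS04} A. Fathi and A. Siconolfi, \emph{Existence of $C^1$ critical subsolutions of the Hamilton--Jacobi equation}, Invent. Math. 155 (2004), 363--388.

\bibitem{FS82} G. B. Folland and E. M. Stein, \emph{Hardy spaces on homogeneous groups}, Mathematical Notes 28, Princeton University Press, 1982.

\bibitem{JSS26} F. Jean, M. Sigalotti and A. Socionovo, \emph{A note on pliability and the openness of the multiexponential map in Carnot groups}, SIGMA 22 (2026), Paper No. 078.

\bibitem{JS17} N. Juillet and M. Sigalotti, \emph{Pliability, or the Whitney extension theorem for curves in Carnot groups}, Anal. PDE 10 (2017), 1637--1661.

\bibitem{JK81} V. Jurdjevic and I. Kupka, \emph{Control systems subordinated to a group action: accessibility}, J. Differential Equations 39 (1981), 186--211.

\bibitem{LM20} E. Le Donne and T. Moisala, \emph{Semigenerated step-3 Carnot algebras and applications to sub-Riemannian perimeter}, arXiv:2004.08619.

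\bibitem{LS16} E. Le Donne and G. Speight, \emph{Lusin approximation for horizontal curves in step 2 Carnot groups}, Calc. Var. Partial Differential Equations 55 (2016), no. 5; arXiv:1602.02607.

\bibitem{PSZ23} A. Pinamonti, G. Speight and S. Zimmerman, \emph{Higher order Whitney extension and Lusin approximation for horizontal curves in the Heisenberg group}, arXiv:2310.06953.

\bibitem{Shi23} H. Shibahara, \emph{A $C^m$ Whitney extension theorem for horizontal curves in free step 2 Carnot groups}, arXiv:2308.01991.

\bibitem{Spe16} G. Speight, \emph{Lusin approximation and horizontal curves in Carnot groups}, Rev. Mat. Iberoam. 32 (2016), 1423--1444.

\bibitem{SZ25} G. Speight and S. Zimmerman, \emph{Directional pliability, Whitney extension, and Lusin approximation for curves in Carnot groups}, arXiv:2505.14678.

\bibitem{SZ26a} G. Speight and S. Zimmerman, \emph{A Lipschitz curve in a Carnot group that is purely unrectifiable by smooth horizontal curves}, arXiv:2604.16618.

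\bibitem{SZ26b} G. Speight and S. Zimmerman, \emph{Quotient maps, pliability, and Lusin approximation in Carnot groups}, arXiv:2611.31017.

\bibitem{Tar51} A. Tarski, \emph{A decision method for elementary algebra and geometry}, 2nd ed., University of California Press, 1951.

\bibitem{Zim18} S. Zimmerman, \emph{The Whitney extension theorem for $C^1$, horizontal curves in the Heisenberg group}, J. Geom. Anal. 28 (2018), 61--83.

\end{thebibliography}

\end{document}
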